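\documentclass{amsart}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[margin=1.25in]{geometry}
\usepackage[parfill]{parskip}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{introthm}{Theorem~\ref{thm:main}}
\newtheorem*{introcorA}{Corollary~\ref{cor:Ug}}
\newtheorem*{introcorB}{Corollary~\ref{cor:loop}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sep}{Sep}
\DeclareMathOperator{\Push}{Push}
\DeclareMathOperator{\Fr}{Fr}
\newcommand{\BHomeo}{B\!\Homeo}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cD}{\mathcal{D}}
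\newcommand{\cW}{\mathcal{W}}
\newcommand{\wt}{\widetilde}

\title{Obstructing virtual Nielsen realisation for reducible 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $U_g$ be the connected sum of $g$ copies of $S^1\times S^2$. We show that for $g\ge5$ no finite index subgroup of $\Out(F_g)$ lifts to $\Homeo(U_g)$. We prove the same for the mapping class group of every closed orientable $3$-manifold with at least six prime factors, and for the loop braid group on at least five loops.
\end{abstract}

\maketitle

\section*{Introduction}

For a compact manifold $M$ write $\Mod(M)=\pi_0\Homeo(M)$, where homeomorphisms may reverse orientation and move the boundary. The generalised Nielsen realisation problem asks which subgroups of $\Mod(M)$ lift to $\Homeo(M)$; in dimensions three and higher it is posed by Mann--Tshishiku \cite[\S1]{MT}. We settle it for finite index subgroups whenever $M$ is an orientable $3$-manifold with enough summands.

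\begin{introthm}
Let $M=M_1\#\cdots\#M_k$, where the $M_i$ are compact orientable $3$-manifolds with $\pi_1M_i\ne1$. Suppose that either
\begin{enumerate}
\item $k=5$ and $|\pi_1M_1|>2$, or
\item $k=3$ and $M_1$ is closed and aspherical.
\end{enumerate}
Let $Q$ be $\Mod(M)$ or its image in $\Out(\pi_1M)$, and let $\Lambda\le Q$ have finite index. Then $\BHomeo(M)\to BQ$ has no section over $B\Lambda$. In particular, $\Lambda$ does not lift to $\Homeo(M)$.
\end{introthm}

By a section over $B\Lambda$ we mean a lift of $B\Lambda\to BQ$ up to homotopy. So the theorem excludes every $M$-bundle over $B\Lambda$ with the tautological monodromy, flat or not. The $M_i$ need not be prime. Among closed orientable manifolds, the theorem therefore covers all those with at least five prime factors except $(\R P^3)^{\#5}$, and all those with at least three prime factors of which one is aspherical.

For $U_g=(S^1\times S^2)^{\#g}$, Brendle--Broaddus--Putman \cite{BBP} showed that $\Mod(U_g)\to\Out(F_g)$ is a split surjection. We determine exactly when there is a splitting on classifying spaces.

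\begin{introcorA}
If $g\ge5$, then $\BHomeo(U_g)\to B\!\Out(F_g)$ has no section over any finite index subgroup, and no such subgroup lifts to $\Homeo(U_g)$. If $g\le4$, then this map has a section.
\end{introcorA}

The last assertion is essentially due to Igusa--Klein--Williams \cite{IKW}, who thicken graphs of rank $g$ to $g$-manifolds using their Jacobians. It shows that five summands cannot be replaced by four in the theorem. We do not decide whether a finite index subgroup of $\Out(F_3)$ or $\Out(F_4)$ lifts to homeomorphisms.

For surfaces of large genus, Morita \cite{Morita} showed that no finite index subgroup of the mapping class group lifts to diffeomorphisms, and Markovic \cite{Markovic} showed that the whole group does not lift to homeomorphisms. Work on reducible $3$-manifolds has concentrated on finite subgroups. Chen--Tshishiku \cite{CT} determined which groups of sphere twists are realised, and Bregman--Tshishiku \cite{BT} found an invariant isotopy class of sphere system for every finite group of mapping classes; see also the survey \cite{survey}. It also follows from Bridson--Vogtmann \cite{BV} that the whole of $\Out(F_g)$ does not lift when $g\ge5$, as a lift would make $\Aut(F_g)$ act on the end compactification $S^3$ of the universal cover of $U_g$. All these $3$-dimensional results rest on torsion. We know of no earlier result that excludes torsion-free finite index subgroups of $\Out(F_g)$, even for smooth actions.

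Our obstruction also applies to motion groups. Let $L_n\subset D^3\subset S^3$ be the unlink with $n$ components. Salter--Tshishiku \cite{ST} proved that for large $n$ its motion group, the loop braid group, is not realised by $C^1$ diffeomorphisms. We remove the differentiability assumption and allow subgroups of finite index.

\begin{introcorB}
For $n\ge5$, neither of the maps
\[
\Homeo_\partial(D^3,L_n)\to\pi_0\Homeo_\partial(D^3,L_n),\qquad
\Homeo(S^3,L_n)\to\pi_0\Homeo(S^3,L_n)
\]
splits over a finite index subgroup.
\end{introcorB}

The starting point is an idea of Boyd--Bregman--Steinebrunner \cite{BBS25}. They fill every $U_g$-bundle by a bundle of $4$-dimensional handlebodies: one cuts along spheres, which is a contractible choice, and extends over the pieces by the Alexander trick. We use such fillings as an obstruction. The filled fibres are aspherical, so any family of graphs with the right monodromy maps into them, and in the universal cover distant points of a graph have distinct images. Since the fibres have dimension four, the Borsuk--Ulam theorem forbids an antipodal $4$-sphere of distant pairs. We construct such a sphere by sliding summands over one another.

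The Borsuk--Ulam step is a fibrewise version of the coarse van Kampen obstruction of Bestvina--Kapovich--Kleiner \cite{BKK}. Our families are built by iterating fibre squares, as are the surface bundles in \cite{Morita}.

\subsection*{Outline of paper}
Section~\ref{sec:prelim} defines the coindex of a family of aspherical complexes and shows that it bounds the dimension of any thickening from below. Section~\ref{sec:double} gives an operation that raises the coindex. In Section~\ref{sec:fill} we adapt the fillings of \cite{BBS25} to allow aspherical summands, and Section~\ref{sec:proof} contains the proofs of the theorem and its corollaries. We use the standard consequences of geometrisation freely \cite{AFW}.

\section{Polyhedral preliminaries}\label{sec:prelim}

Bundles have connected base and fibre, and a tilde denotes a universal cover. We begin with a standard fact.

\begin{lem}\label{lem:fibres}
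Let $f\colon X\to Y$ be a simplicial map of locally finite complexes with contractible point inverses. Then $f^{-1}(O)\to O$ is a weak equivalence for every open $O\subseteq Y$.
\end{lem}
\begin{proof}
Let $y\in Y$ have barycentric coordinates $y_v$, and let $\epsilon>0$ be smaller than each non-zero $y_v$. The neighbourhood $O_y=\{z : |z_v-y_v|<\epsilon\text{ for all }v\}$ is star-shaped about $y$. A point of $f^{-1}(O_y)$ over $z$ has the form $\sum z_vx_v$ with $x_v\in f^{-1}(v)$. Replacing $z$ by $(1-t)z+ty$ deformation retracts $f^{-1}(O_y)$ onto $f^{-1}(y)$. Thus $f$ is a weak equivalence over each member of a basis, and \cite[Theorem 6]{McCord} applies.
\end{proof}

\begin{defn}
A \emph{family} is a PL map $p\colon E\to B$ of compact connected polyhedra such that $B$ is aspherical, $p$ is surjective on $\pi_1$, and the lift $\wt p\colon\wt E\to\wt B$ has contractible point inverses. We write
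\[
1\longrightarrow N\longrightarrow\Pi\longrightarrow\Gamma\longrightarrow1
\]
for the extension given by $\Pi=\pi_1E$ and $\Gamma=\pi_1B$. A section of $p$ determines a splitting $\Pi=N\rtimes\Gamma$.
\end{defn}

Let $Z_r$ be the $r$-fold fibre product of $\wt E$ over $\wt B$, with $Z_0=\wt B$. It is a regular cover of the compact polyhedron $E\times_B\dots\times_BE$, with deck group $\Pi\times_\Gamma\dots\times_\Gamma\Pi$. Each coordinate projection $Z_r\to Z_{r-1}$ covers a PL map of compact polyhedra and has contractible point inverses, so Lemma~\ref{lem:fibres} applies to it. In particular every $Z_r$ is contractible, and $E$ is aspherical.

We abbreviate $Z=Z_2$. The group $\Pi$ acts diagonally on $Z$, and $\tau$ denotes the involution $(x,y)\mapsto(y,x)$.

\begin{defn}
A subset of $Z$ is \emph{bounded} if it lies in $\Pi\cdot C$ for some compact $C\subseteq Z$. A map $\alpha\colon S^m\to Z$ is \emph{antipodal} if $\alpha(-t)=\tau\alpha(t)$. The family has \emph{coindex at least $m$} if every bounded set is avoided by some antipodal map $S^m\to Z$.
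\end{defn}

Every bounded set lies in one that is closed and $\tau$-invariant. If $\Pi^\circ\le\Pi$ has finite index and image $\Gamma^\circ\le\Gamma$, then $\wt E/\Pi^\circ\to\wt B/\Gamma^\circ$ is a family with the same space $Z$ and the same bounded sets. So the coindex is unchanged by passing to finite covers.

\begin{lem}\label{lem:start}
The family $S^1\vee S^1\to *$ has coindex at least $1$. If $Y$ is a closed orientable aspherical $3$-manifold, then $Y\to *$ has coindex at least $2$.
\end{lem}
\begin{proof}
In the first case $\wt E$ is a tree, and the distance $d(x,y)$ is bounded on any bounded set of pairs. Choose $a,b,c$ at distance $R$ from a vertex, in three different directions. Moving one coordinate at a time along geodesics gives a path
\[
(a,b)\to(c,b)\to(c,a)\to(b,a)
\]
on which $d\ge R$. Together with its image under $\tau$ it forms an antipodal loop.

In the second case $\wt Y$ is diffeomorphic to $\R^3$. As $\Diff(\R^3)\simeq\mathrm O(3)$, the smooth $\R^3$-bundle $Z/\Pi\to Y$ is fibrewise diffeomorphic to a vector bundle. The preimage in $Z$ of a closed disc bundle is bounded, and its complement is homotopy equivalent to $S^2$. Hence every bounded set lies in a bounded set with simply connected complement. Given a $\tau$-invariant bounded set $A_0$, choose such sets $A_1\supseteq A_0$ and $A_2\supseteq A_1\cup\tau A_1$. Join some point $z\notin A_2\cup\tau A_2$ to $\tau z$ by a path outside $A_2$. This path and its image under $\tau$ form an antipodal loop outside $A_1$, which bounds a disc outside $A_1$. The disc and its image under $\tau$ form an antipodal $2$-sphere outside $A_0$.
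\end{proof}

\begin{prop}\label{prop:obstruction}
Let $p\colon E\to B$ be a family of coindex at least $m$, and let $V\to B$ be a fibre bundle whose fibre is an aspherical topological $d$-manifold without boundary. If there is an injective homomorphism $\phi\colon\Pi\to\pi_1V$ over $\Gamma$, then $d>m$.
\end{prop}
\begin{proof}
Since $\wt B$ is contractible, $\wt V\cong\wt B\times X$ over $\wt B$, where $X$ is a contractible $d$-manifold. Let $\Pi$ act on $\wt V$ through $\phi$. The bundle $(\wt E\times_{\wt B}\wt V)/\Pi\to E$ has fibre $X$, so it has a section. This gives an equivariant map $f\colon\wt E\to\wt V$ over $\wt B$.

We claim that $A=\{(x,y)\in Z: f(x)=f(y)\}$ is bounded. Choose a compact $C\subseteq\wt E$ with $\Pi\cdot C=\wt E$. As $\phi$ is injective, the set $S$ of those $\gamma\in\Pi$ for which $\phi(\gamma)f(C)$ meets $f(C)$ is finite. Any point of $A$ can be translated so that $x\in C$, and then $y\in S\cdot C$. This proves the claim.

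Let $\mathrm{Conf}=(X\times X)\setminus\Delta$. Composing an antipodal map $S^m\to Z\setminus A$ with $f\times f$ and projecting gives an antipodal map $S^m\to\mathrm{Conf}$. We finish as in \cite{BKK}, using mod $2$ coefficients. By duality
\[
H_{i+1}(X\times X,\mathrm{Conf})\cong H_c^{2d-i-1}(X)\cong H_{i+1-d}(X),
\]
so $H^i(\mathrm{Conf})=0$ for $i\ge d$. Let $w_1\in H^1(\mathrm{Conf}/\tau)$ classify the double cover. By the Gysin sequence, multiplication by $w_1$ is injective on $H^i(\mathrm{Conf}/\tau)$ for $i\ge d$. These groups vanish for large $i$, so $w_1^d=0$. But the induced map $\R P^m\to\mathrm{Conf}/\tau$ pulls $w_1$ back to the generator, and therefore $m<d$.
\end{proof}

\section{Doubling a family}\label{sec:double}

\begin{defn}
The \emph{double} of a family $p\colon E\to B$ is the map
\[
p'\colon E'=(E\times_BE)\cup_\Delta(E\times_BE)\longrightarrow E,
\]
where the two copies are glued along the diagonal and $p'$ is the first projection on each. The diagonal is a section of $p'$.
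\end{defn}

The fibre of $p'$ over $q$ is the wedge, taken at $q$, of two copies of the fibre of $p$ through $q$. We mark all objects associated to $p'$ with a prime.

\begin{lem}\label{lem:double}
The double is a family. It has $\Gamma'=\Pi$ and $N'=N*N$, and $\Gamma'$ acts on each free factor of $N'$ by the conjugation action of $\Pi$ on $N$.
\end{lem}
\begin{proof}
The base $E$ is aspherical. Take any $q\in E$ as base point, and let $Y$ be the fibre of $p$ through $q$. It is the quotient by $N$ of a point inverse of $\wt p$, so it is aspherical with fundamental group $N$. We have $\pi_1(E\times_BE)=\Pi\times_\Gamma\Pi=N\rtimes\Pi$, where $N$ comes from $\{q\}\times Y$ and $\Pi$ comes from the diagonal. By van Kampen's theorem
\[
\Pi'=(N\rtimes\Pi)*_\Pi(N\rtimes\Pi)=(N*N)\rtimes\Pi .
\]
Hence the fibre $Y\vee Y$ of $p'$ over $q$ has fundamental group mapping isomorphically onto $N'$. The point inverses of $\wt p'$ over lifts of $q$ are therefore universal covers of $Y\vee Y$, and these are contractible.
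\end{proof}

To raise the coindex we will contract a sphere of distant pairs inside the double. We first move the wedge point to one member of each pair, and then let that member escape into the second copy, where it no longer constrains the other.

\begin{prop}\label{prop:raise}
If $p$ has a section and has coindex at least $m\ge1$, then its double has coindex at least $m+1$.
\end{prop}
\begin{proof}
Lift the two copies of $E\times_BE$ to maps $j_1,j_2\colon Z\to\wt E'$ with
\[
\wt p'j_i(q,x)=q,\qquad j_1(q,q)=j_2(q,q).
\]
Let $r_i\colon E'\to E$ be the second projection on the $i$th copy and the first projection on the other. It lifts to a map $\wt r_i$ satisfying $\wt r_ij_i(q,x)=x$, $\wt r_ij_{3-i}(q,x)=q$ and $\wt p\,\wt r_i=\wt p\,\wt p'$. Thus $\wt r_i\times\wt r_i$ maps $Z'$ to $Z$. It is equivariant along a homomorphism $\Pi'\to\Pi$, so it sends bounded sets to bounded sets.

Let $A'\subseteq Z'$ be bounded and $\tau$-invariant. Choose a closed bounded set $A\subseteq Z$ containing both images of $A'$, and put $\Omega=Z\setminus A$. For $(q,x,y)\in Z_3$ we then have
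\begin{align}
(j_1(q,x),j_1(q,y))&\notin A'&&\text{if }(x,y)\in\Omega,\label{eq:same}\\
(j_2(q,x),j_1(q,y))&\notin A'&&\text{if }(q,y)\in\Omega\text{ or }(x,q)\in\Omega.\label{eq:opposite}
\end{align}
Let $\alpha=(x,y)\colon S^m\to\Omega$ be antipodal, so that $x,y$ now denote maps $S^m\to\wt E$. Let $s$ be a section of $\wt p$ and set $q=s\,\wt p\,x$. Then $q(-t)=q(t)$, so by \eqref{eq:same}
\[
\beta=(j_1(q,x),j_1(q,y))\colon S^m\longrightarrow Z'\setminus A'
\]
is antipodal. It suffices to show that $\beta$ is null-homotopic in $Z'\setminus A'$. Indeed, we can then extend it over the upper hemisphere of $S^{m+1}$, and over the lower hemisphere by symmetry.

By Lemma~\ref{lem:fibres}, the projection $Z_3\to Z$ forgetting the first coordinate is a weak equivalence over $\Omega$. The two lifts $(q,x,y)$ and $(x,x,y)$ of $\alpha$ are therefore homotopic in the preimage of $\Omega$. By \eqref{eq:same}, $\beta$ is homotopic outside $A'$ to
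\[
(j_1(x,x),j_1(x,y))=(j_2(x,x),j_1(x,y)).
\]

As $Z$ is contractible, $\alpha$ extends to $(\bar x,\bar y)\colon D^{m+1}\to Z$. We claim that there is an $n\in N$ for which $(n\bar x,\bar x)$ takes values in $\Omega$. Choose a compact $C\subseteq\wt E$ that contains the image of $\bar x$ and satisfies $A\subseteq\Pi\cdot(C\times C)$. Let $S$ be the finite set of those $\gamma\in\Pi$ for which $\gamma C$ meets $C$. If $c\in C$ and $(nc,c)\in\gamma(C\times C)$, then $\gamma$ and $\gamma^{-1}n$ lie in $S$. So any $n\notin S\cdot S$ will do. Such an $n$ exists, because $Z$ would be bounded if $N$ were finite.

Now apply Lemma~\ref{lem:fibres} to the projection forgetting the second coordinate. The lifts $(x,x,y)$ and $(x,nx,y)$ of $\alpha$ are homotopic in the preimage of $\Omega$. By the first case of \eqref{eq:opposite}, $\beta$ is homotopic outside $A'$ to $(j_2(x,nx),j_1(x,y))$. This map extends over the disc as
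\[
(j_2(\bar x,n\bar x),j_1(\bar x,\bar y)),
\]
which avoids $A'$ by the second case of \eqref{eq:opposite}.
\end{proof}

\section{Fibrewise fillings}\label{sec:fill}

The main theorem of \cite{BBS25} says that every topological $U_g$-bundle is the fibrewise boundary of a bundle of handlebodies $(S^1\times D^3)^{\natural g}$. We need a version that allows aspherical summands. The method is that of \cite{BBS25}, carried out one simplex at a time. A similar cut-and-cap construction gives the splitting map of \cite{BBS26}.

Let $M$ be a closed orientable $3$-manifold that is not prime and has torsion-free fundamental group. Its irreducible prime factors are then aspherical. A \emph{separating system} $\Sigma\subset M$ is a disjoint union of smooth spheres, none bounding a ball and no two parallel, such that cutting along $\Sigma$ and capping off with balls yields irreducible manifolds. Separating systems form a topological poset under inclusion, with nerve $\Sep_\bullet(M)$. It is proved in \cite[\S3]{BBS24} that the fat realisation $\|\Sep_\bullet(M)\|$ is contractible. By isotopy extension, a continuous family of separating systems over a simplex is trivial.

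\begin{lem}\label{lem:spheres}
Let $T\to B$ be a smooth $M$-bundle over a compact polyhedron. There is a triangulation of $B$ and, over each closed simplex $\sigma$, a family $\Sigma_\sigma\subset T|_\sigma$ of separating systems, such that $\Sigma_\sigma|_{\sigma'}\subseteq\Sigma_{\sigma'}$ whenever $\sigma'$ is a face of $\sigma$.
\end{lem}
\begin{proof}
Let $X_n\to B$ be the associated bundle with fibre $\Sep_n(M)$. Then $\|X_\bullet\|\to B$ is a bundle with contractible fibre. Let $\mathcal X$ be the diagonal of the bisimplicial set of singular simplices of $X_\bullet$. Its realisation is naturally weakly equivalent to $\|X_\bullet\|$ \cite[Theorem 7.1 and Lemma 1.7]{ERW}, so $|\mathcal X|\to B$ is a homotopy equivalence. By simplicial approximation, a homotopy inverse is represented by a simplicial map from an ordered triangulation of $B$ to $\mathcal X$. The composite $f\colon B\to|\mathcal X|\to B$ is homotopic to the identity, so $f^*T\cong T$.

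Each $k$-simplex $\sigma$ now carries a chain $\Sigma^0\subseteq\dots\subseteq\Sigma^k$ of families of separating systems in $f^*T|_\sigma$, and each of its faces carries the restriction of a subchain. Put $\Sigma_\sigma=\Sigma^0$.
\end{proof}

For a closed connected $3$-manifold $P$, let $c(P)$ be the cone on $P$ if $P\cong S^3$, and $P\times[0,\infty)$ otherwise. Homeomorphisms of $P$ extend canonically over $c(P)$, and $\Homeo_\partial(c(P))$ is contractible. For the cone this is the Alexander trick. For the product, conjugate a homeomorphism by translation through $t$, extend by the identity on $P\times[0,t]$, and let $t\to\infty$.

Given a separating system $\Sigma$, cut $M$ along it and cone off the new boundary spheres, obtaining closed manifolds $P$. Glue the $c(P)$ together by identifying the two cones on each sphere of $\Sigma$. This gives a $4$-manifold $W_\Sigma$ with boundary $M$, containing a union $\cD_\Sigma$ of $3$-discs with boundary $\Sigma$. Up to homotopy, $W_\Sigma$ is a graph with the aspherical prime factors of $M$ attached at vertices. So it is aspherical, and $\pi_1M\to\pi_1W_\Sigma$ is an isomorphism. A \emph{filling} of $(M,\Sigma)$ is a pair homeomorphic to $(W_\Sigma,\cD_\Sigma)$ relative to $M$.

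\begin{lem}\label{lem:filling}
\leavevmode
\begin{enumerate}
\item The restriction $\Homeo(W_\Sigma,\cD_\Sigma)\to\Homeo(M,\Sigma)$ has a continuous section and contractible kernel.
\item If $\Sigma'\subseteq\Sigma$ is a separating system and $\cD'\subseteq\cD_\Sigma$ consists of the discs bounded by $\Sigma'$, then $(W_\Sigma,\cD')$ is a filling of $(M,\Sigma')$.
\end{enumerate}
\end{lem}
\begin{proof}
The section in (1) extends a homeomorphism first over the discs, by coning, and then over the pieces $c(P)$. The second of these extensions also shows that the kernel is homeomorphic to a product of copies of $\Homeo_\partial(D^3)$ and of the groups $\Homeo_\partial(c(P))$. All of these are contractible.

For (2), let $P'$ be one of the irreducible manifolds determined by $\Sigma'$. Each sphere of $\Sigma\setminus\Sigma'$ lying in $P'$ bounds a ball there. So these spheres divide $P'$, in the pattern of a tree, into a punctured copy of $P'$ and some punctured $3$-spheres. The corresponding component of $W_\Sigma$ cut along $\cD'$ is thus a boundary connected sum of $c(P')$ with $4$-discs, and is homeomorphic to $c(P')$. Now extend the identity of $M$ to a homeomorphism $\cD'\to\cD_{\Sigma'}$, and then over each piece, using that every homeomorphism of $P'$ extends over $c(P')$.
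\end{proof}

\begin{prop}\label{prop:fill}
Let $M$ be any closed orientable $3$-manifold with torsion-free fundamental group. Every topological $M$-bundle $T\to B$ over a compact polyhedron is the fibrewise boundary of a bundle $\cW\to B$ whose fibre is an aspherical, possibly non-compact, $4$-manifold $W$ with $\pi_1M\to\pi_1W$ an isomorphism.
\end{prop}
\begin{proof}
If $M$ is $S^3$ or $S^1\times S^2$ this is a case of \cite{BBS25}, and if $M$ is aspherical we take $T\times[0,\infty)$. So assume that $M$ is not prime. Since $\Diff(M)\to\Homeo(M)$ is a weak equivalence \cite{Cerf,Hatcher}, we may take $T$ to be smooth and apply Lemma~\ref{lem:spheres}.

By induction over skeleta we construct $\cW$ together with families of discs $\cD_\sigma\subset\cW|_\sigma$. We require that $(\cW|_\sigma,\cD_\sigma)$ be a trivial bundle of pairs whose fibres are fillings of the fibres of $(T|_\sigma,\Sigma_\sigma)$, and that $\cD_\sigma|_{\sigma'}\subseteq\cD_{\sigma'}$ for each face $\sigma'$.

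Suppose that this has been done over $\partial\sigma$, and fix a trivialisation $(T|_\sigma,\Sigma_\sigma)\cong\sigma\times(M,\Sigma)$. Over a proper face $\sigma'$, let $\cD'_{\sigma'}\subseteq\cD_{\sigma'}$ consist of the discs bounded by $\Sigma_\sigma|_{\sigma'}$. These families agree over common faces. By Lemma~\ref{lem:filling}(2) there are trivialisations
\[
(\cW|_{\sigma'},\cD'_{\sigma'})\cong\sigma'\times(W_\Sigma,\cD_\Sigma).
\]
Using the section in Lemma~\ref{lem:filling}(1), we can make them extend the chosen trivialisation of $T$. As the kernel is contractible, we can then make them compatible with passing to faces, by induction on $\dim\sigma'$. They now assemble to a trivialisation over $\partial\sigma$, along which we attach $\sigma\times(W_\Sigma,\cD_\Sigma)$.

The resulting map $\cW\to B$ is trivial over each closed simplex of a finite triangulation, so it is a fibre bundle.
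\end{proof}

\begin{cor}\label{cor:bound}
Let $p\colon E\to B$ be a family with a section and of coindex at least $4$. If $T\to B$ is a bundle of compact orientable $3$-manifolds, then there is no injective homomorphism $\Pi\to\pi_1T$ over $\Gamma$.
\end{cor}
\begin{proof}
Suppose that $\phi$ is such a homomorphism. If the fibre has boundary, glue two copies of $T$ along their fibrewise boundary. The result retracts onto $T$ over $B$, so we may assume that the fibre is closed.

Let $\pi$ be the fundamental group of the fibre. The section of $p$ and the map $\phi$ give a splitting $\pi_1T=\pi\rtimes\Gamma$. By the prime decomposition, $\pi$ is a free product of finite groups and torsion-free groups. Being finitely generated, it has a characteristic torsion-free subgroup $\pi^\circ$ of finite index. Replace $T$ by the cover with fundamental group $\pi^\circ\rtimes\Gamma$, and replace $\Pi$ by the preimage of this group under $\phi$. This changes neither the base nor the coindex.

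Now let $V$ be the fibrewise interior of the bundle $\cW$ from Proposition~\ref{prop:fill}. Then $\pi_1V\cong\pi_1T$ over $\Gamma$, which contradicts Proposition~\ref{prop:obstruction} with $d=m=4$.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

It remains to map our families into mapping class groups. Let $M$ be a compact orientable $3$-manifold and $D$ a $3$-disc in its interior. Let $\Mod(M,D)$ be the group of isotopy classes of diffeomorphisms fixing $D\cup\partial M$ pointwise. It acts on $\pi=\pi_1M$, where the base point lies in $D$. We write $\pi^2$ for the subgroup generated by squares, which is characteristic and of finite index.

\begin{lem}\label{lem:push}
There is a homomorphism $\Push\colon\pi^2\to\Mod(M,D)$ such that $\Push(a)$ acts on $\pi$ as conjugation by $a$, and $f\Push(a)f^{-1}=\Push(f_*a)$ for all $f\in\Mod(M,D)$.
\end{lem}
\begin{proof}
The space of orientation-preserving embeddings of $D$ in the interior of $M$ is homotopy equivalent to the oriented frame bundle $\Fr^+(M)$. Isotopy extension gives the usual disc-pushing homomorphism $\pi_1\Fr^+(M)\to\Mod(M,D)$, which has both properties. Since $M$ is parallelisable, $\pi_1\Fr^+(M)\cong\pi\times\Z/2$. The subgroup of this group generated by squares is characteristic and projects isomorphically onto $\pi^2$. We restrict to that subgroup.
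\end{proof}

\begin{defn}
A family with a section is \emph{carried by $M$} if, for some disc $D$, there are a homomorphism $\rho\colon\Gamma\to\Mod(M,D)$ and a $\Gamma$-equivariant injective homomorphism $\iota\colon N\to\pi^2$.
\end{defn}

\begin{lem}\label{lem:carry}
Suppose that $p$ is carried by $M$, and let $M'$ be a compact orientable $3$-manifold with $\pi_1M'\ne1$. Then the double of $p$ is carried by $M\#M'$.
\end{lem}
\begin{proof}
By Lemma~\ref{lem:push}, the formula $(n,\gamma)\mapsto\Push(\iota n)\rho(\gamma)$ defines a homomorphism from $\Pi=N\rtimes\Gamma$ to $\Mod(M,D)$. It makes $\iota$ equivariant for the conjugation action of $\Pi$ on $N$.

Form the connected sum along a small ball in the interior of $D$, and let $D'\subset D$ be a disc that contains the base point and misses this ball. Extending by the identity gives
\[
\rho'\colon\Gamma'=\Pi\longrightarrow\Mod(M\#M',D').
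\]
The resulting action on $\pi*\pi_1M'$ is the previous one on $\pi$ and is trivial on $\pi_1M'$.

Choose $1\ne w\in\pi_1M'$. Define $\iota'$ on $N'=N*N$ to be $\iota$ on the first factor and $w\,\iota(-)\,w^{-1}$ on the second. It is injective by the normal form for free products, and it is equivariant by Lemma~\ref{lem:double}. Its image lies in the subgroup generated by squares, as that subgroup is normal.
\end{proof}

\begin{thm}\label{thm:main}
Let $M=M_1\#\cdots\#M_k$, where the $M_i$ are compact orientable $3$-manifolds with $\pi_1M_i\ne1$. Suppose that either
\begin{enumerate}
\item $k=5$ and $|\pi_1M_1|>2$, or
\item $k=3$ and $M_1$ is closed and aspherical.
\end{enumerate}
Let $Q$ be $\Mod(M)$ or its image in $\Out(\pi_1M)$, and let $\Lambda\le Q$ have finite index. Then $\BHomeo(M)\to BQ$ has no section over $B\Lambda$. In particular, $\Lambda$ does not lift to $\Homeo(M)$.
\end{thm}
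\begin{proof}
In case (1), the group $\pi_1M_1*\pi_1M_2$ contains a copy of $F_2$, and hence so does each of its finite index subgroups. Thus $M_1\#M_2$ carries $S^1\vee S^1\to *$, and we double this family three times. In case (2), $M_1$ carries $Y\to *$, where $Y$ is the finite cover of $M_1$ with fundamental group $(\pi_1M_1)^2$, and we double twice. By Lemma~\ref{lem:start}, Proposition~\ref{prop:raise} and Lemma~\ref{lem:carry}, we obtain in both cases a family $p\colon E\to B$ of coindex at least $4$ that is carried by $M$.

Suppose that there is a section over $B\Lambda$. Passing to a finite cover of $p$, we may replace $\Gamma$ by the preimage of $\Lambda$ under $\Gamma\to\Mod(M,D)\to Q$. The composite
\[
B\longrightarrow B\Lambda\longrightarrow\BHomeo(M)
\]
then classifies an $M$-bundle $T\to B$ whose monodromy in $\Out(\pi)$ is the one induced by $\rho$.

As $B$ is aspherical, $\pi_1T$ is an extension of $\Gamma$ by $\pi$. The non-trivial free product $\pi$ has trivial centre, so this extension is pulled back from $\Aut(\pi)\to\Out(\pi)$. Hence $\pi_1T\cong\pi\rtimes_\rho\Gamma$ over $\Gamma$. Now $\iota$ embeds $\Pi=N\rtimes\Gamma$ in $\pi_1T$, contradicting Corollary~\ref{cor:bound}.

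Finally, a lift $\Lambda\to\Homeo(M)$ would induce a section over $B\Lambda$.
\end{proof}

We turn to the corollaries. For the existence statement below we include a short variant of the construction in \cite{IKW}. The injectivity of the Abel--Jacobi map, reproved along the way, is due to Baker--Faber \cite{BF}, and the treatment of distance functions follows Grove--Shiohama \cite{GS}.

\begin{cor}\label{cor:Ug}
If $g\ge5$, then $\BHomeo(U_g)\to B\!\Out(F_g)$ has no section over any finite index subgroup, and no such subgroup lifts to $\Homeo(U_g)$. If $g\le4$, then this map has a section.
\end{cor}
\begin{proof}
The first statement is a case of Theorem~\ref{thm:main}. For $g\le1$ the group $\Out(F_g)$ lifts to $\Homeo(U_g)$, so let $2\le g\le4$. The spine $K$ of reduced outer space is a contractible complex with a cocompact action of $\Out(F_g)$ \cite{CV}. Its points are marked metric graphs $G$ of rank $g$ without separating edges. We will thicken these graphs equivariantly.

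Give $C_1(G;\R)$ the inner product in which distinct edges are orthogonal and $\langle e,e\rangle$ is the length $\ell(e)$. Let $h$ be the orthogonal projection onto $H_1(G;\R)$; it is compatible with subdivision. Let $J(G)$ be the quotient of $G\times H_1(G;\R)$ in which $(y,v)\sim(x,v+h(c))$ for every path $c$ from $x$ to $y$. This is a flat $g$-torus, and the Abel--Jacobi map $u\colon G\to J(G)$, $u(x)=[x,0]$, is affine on edges. Both are natural under isometries. They vary continuously over $K$, because $h(e)$ is dual to the functional $z\mapsto\ell(e)z_e$ under the form $\sum\ell(e)z_e^2$ on $H_1$, and this form stays positive definite when a forest shrinks to length zero.

Let $c$ be an embedded arc from $x$ to $y\ne x$, and subdivide so that it is an edge path. The chain $i=c-h(c)$ is orthogonal to all cycles, so $\ell(e)i_e$ is the increment along $e$ of some function $\varphi$ on the vertices. We claim that $|i_e|<1$ for every edge $e$. Assume that $i_e>0$, reversing $e$ if necessary, and let $S$ be the set of vertices where $\varphi$ is at most its value at the start of $e$. All edges leaving $S$ have positive coefficient in $i$, and these coefficients sum to at most $1$ because $\partial i=y-x$. As $e$ does not separate, it is not the only edge leaving $S$, and the claim follows. In particular the non-zero chain $i$ is not integral, so $u$ is injective. Moreover,
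\begin{equation}\label{eq:acute}
\langle h(e),h(c)\rangle=\ell(e)(1-i_e)>0\qquad\text{for each edge $e$ of $c$.}
\end{equation}

Let $\delta$ be the distance from $u(G)\times\{0\}$ in $J(G)\times\R^{4-g}$. By injectivity and cocompactness there is an $\epsilon>0$, independent of $G$, with the following property. Whenever $0<\delta(z)\le3\epsilon$, the points of $u(G)$ nearest to $z$ come from a subtree of $G$ that maps into a Euclidean ball about $z$. Such a $z$ is not a convex combination of nearest points $u(x_1),\dots,u(x_r)$. For otherwise $r\ge2$, and we may take $x_1$ to be a leaf of the tree spanned by the $x_j$. If $e$ is the edge of this tree leaving $x_1$, then \eqref{eq:acute} gives $\langle h(e),z-u(x_1)\rangle>0$, and moving along $e$ brings us closer to $z$.

Thus a hyperplane separates $z$ from its nearest points. So near $z$ there is a constant vector field along which $\delta$ increases at a definite rate, and this persists for nearby $G$. Convolve $\delta$ with a radial bump function of small support, the same for all $G$. By cocompactness we obtain a smooth function $\delta'$ that has $2\epsilon$ as a regular value. The compact $4$-manifolds $V_G=\{\delta'\le2\epsilon\}$ contain $u(G)$ and form an $\Out(F_g)$-equivariant bundle over $K$.

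Patching the local vector fields gives a flow that identifies $V_G$ with $\{\delta\le2\epsilon\}$. When $G$ is a rose with equal edge lengths, $u(G)$ is the $1$-skeleton of a cubical torus, so $V_G$ is an orientable handlebody with core $u(G)$. Hence the $\partial V_G$ form an equivariant $U_g$-bundle over $K$, and the action on its fundamental group is that given by the markings. Its Borel construction is classified by the required section.
\end{proof}

\begin{cor}\label{cor:loop}
For $n\ge5$, neither of the maps
\[
\Homeo_\partial(D^3,L_n)\to\pi_0\Homeo_\partial(D^3,L_n),\qquad
\Homeo(S^3,L_n)\to\pi_0\Homeo(S^3,L_n)
\]
splits over a finite index subgroup.
\end{cor}
\begin{proof}
The exterior $M$ of $L_n$ in $S^3$ is a connected sum of $n$ solid tori, and $\pi$ is free on meridians $x_1,\dots,x_n$. Let $\bar\pi=(\Z/3)^{*n}$ be its quotient by the cubes of the meridians. We construct a family carried by $M$ as in case (1) of Theorem~\ref{thm:main}, making the following choices. As $\Z/3*\Z/3$ is generated by squares and contains $F_2$, we can choose the initial copy of $F_2$ in $\langle x_1,x_2\rangle^2$ so that it injects into $\bar\pi$. In Lemma~\ref{lem:carry} we take $w=x_3,x_4,x_5$ in turn. By the normal form for free products, the final group $N$ also injects into $\bar\pi$.

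Extension by the identity maps $\Mod(M,D)$ to both groups of mapping classes in the statement, where $D^3$ is the closure of $S^3\setminus D$. Suppose that either map splits over a finite index subgroup. After passing to a finite cover of the family, $\Gamma$ then acts on $(S^3,L_n)$ by homeomorphisms and induces the outer action $\rho$ on $\pi$.

Let $X$ be the cover of $S^3$ branched along $L_n$ with deck group $\bar\pi$. It is a simply connected $3$-manifold on which $\bar\pi$ acts properly and cocompactly. Homeomorphisms of $(S^3,L_n)$ permute the meridians up to conjugacy and inversion, so they lift to $X$. The pairs consisting of an element of $\Gamma$ and a lift of its action form an extension of $\Gamma$ by $\bar\pi$. As $\bar\pi$ has trivial centre, this extension is $\bar\pi\rtimes_\rho\Gamma$.

Choose a characteristic torsion-free subgroup $\bar\pi^\circ\le\bar\pi$ of finite index. Then
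\[
T=(\wt B\times X)/(\bar\pi^\circ\rtimes\Gamma)\longrightarrow B
\]
is a bundle of closed orientable $3$-manifolds. Its fundamental group contains the finite index subgroup $(N\cap\bar\pi^\circ)\rtimes\Gamma$ of $\Pi$, which contradicts Corollary~\ref{cor:bound}.
\end{proof}

\end{document}
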